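# Teaching can require nearly quadratically many examples in the VC dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite concept classes of VC dimension at most $d$ whose non-clashing teaching dimension is $\Omega(d^2/\log^3 d)$. This answers negatively the question of Kirkpatrick, Simon and Zilles whether the non-clashing teaching dimension is at most the VC dimension. It also disproves the conjecture that the recursive teaching dimension is linear in the VC dimension. For both parameters, the $O(d^2)$ upper bound of Hu, Wu, Li and Wang is therefore optimal up to logarithmic factors. The same lower bound holds for the family of all balls of a split graph, and for stable sample compression.

## 1. Introduction

A *concept class* is a family $\mathcal C$ of subsets of a finite set $X$. Its VC dimension $\mathrm{VCD}(\mathcal C)$ is the largest size of a set $Y\subseteq X$ on which $\mathcal C$ has $2^{|Y|}$ traces. The dual VC dimension is defined by exchanging points and concepts. A point *separates* two concepts if it belongs to exactly one of them.

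A *teaching set* for $c\in\mathcal C$ is a set of points that separates $c$ from every other concept. Let $\mathrm{TD}_{\min}(\mathcal C)$ be the smallest size of a teaching set of any concept. The *recursive teaching dimension* $\mathrm{RTD}(\mathcal C)$ is the maximum of $\mathrm{TD}_{\min}$ over the nonempty subclasses of $\mathcal C$.

A map $c\mapsto T(c)\subseteq X$ is *non-clashing* if any two distinct concepts $c,c'$ are separated by a point of $T(c)\cup T(c')$. The *non-clashing teaching dimension* $\mathrm{NCTD}(\mathcal C)$ is the least possible value of $\max_c|T(c)|$. It is a lower bound for every teaching model that is collusion-free in the sense of Goldman and Mathias [10]. In particular, $\mathrm{NCTD}\le\mathrm{RTD}$ [8, 15].

### Previous results

Two questions are central to the subject.

1. Is $\mathrm{RTD}=O(\mathrm{VCD})$? This was posed by Simon and Zilles [19] and is known as the RTD conjecture.
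2. Is $\mathrm{NCTD}\le\mathrm{VCD}$? This was posed in [8, 15]. Chalopin, Chepoi, Mc Inerney and Ratel [4] suggested the balls of a graph as a possible source of counterexamples.

Write $d$ for the VC dimension. Building on [17], Chen, Cheng and Tang [5] proved $\mathrm{RTD}=O(d2^d)$. Hu, Wu, Li and Wang [13] improved this to $O(d^2)$, which is also the best established upper bound for NCTD.

To my knowledge, the largest previously known ratio $\mathrm{RTD}/\mathrm{VCD}$ was $5/3$ [5], and no class with $\mathrm{NCTD}>\mathrm{VCD}$ was known. The lower bounds in [6] concern greedy constructions of teaching sets, not the optimum. A preprint of Liu and Li [16] claims a positive answer to Question 2, although the question is still posed in the later paper [14]. Theorem 1 shows that the claimed inequality is false.

### New results

**Theorem 1.** There is an absolute constant $\gamma>0$ such that, for every sufficiently large $d$, some finite class $\mathcal C$ has VC dimension and dual VC dimension at most $d$ and satisfies
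$$\mathrm{RTD}(\mathcal C)\ \ge\ \mathrm{NCTD}(\mathcal C)\ \ge\ \gamma\,\frac{d^2}{\log^3 d}.$$

Thus both questions have negative answers. The worst-case value of each parameter is $d^{2-o(1)}$.

**Theorem 2.** For every sufficiently large $d$, there is a split graph with a universal vertex whose family $\mathcal B$ of all balls satisfies $\mathrm{VCD}(\mathcal B)\le d$ and $\mathrm{NCTD}(\mathcal B)\ge\gamma d^2/\log^3 d$.

A sample compression scheme selects a subset $\kappa(S)$ of each realizable labelled sample $S$. From this subset, and possibly side information, it reconstructs a hypothesis $A(S)$ consistent with $S$. The scheme is *stable* if $A(S')=A(S)$ whenever $\kappa(S)\subseteq S'\subseteq S$; see [1, 11].

**Corollary 3.** Every stable compression scheme for the class in Theorem 1 retains at least $\gamma d^2/\log^3d$ examples from some sample, even with unlimited side information.

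*Proof.* Let $S_c$ be the whole domain labelled by $c$. Suppose $c$ and $c'$ agree on the points of $S'=\kappa(S_c)\cup\kappa(S_{c'})$. Stability gives $c=A(S_c)=A(S')=A(S_{c'})=c'$. Hence $c\mapsto\kappa(S_c)$ is non-clashing. ∎

So the sample compression conjecture, which asks for schemes of size $O(d)$, is false for stable schemes. We prove nothing about unrestricted schemes, for which an $O(d^2\log^2d)$ upper bound was recently obtained [3].

### Outline

We construct a $KL$-regular graph on concepts in which each point separates a concept from at most three of its neighbours. This forces $\mathrm{NCTD}\ge KL/6$. If adjacent concepts differed in only one point, the degree could be at most twice the VC dimension [12]. Our adjacent concepts differ in many points.

There are $L$ levels. Each level places a copy of the previous class, with its own points, at every element of a finite group. Each concept acquires $K$ new neighbours, which imitate it on all points of its own copy. To control the points of the other copies, we propagate their labels through the Cayley graph, allowing a label to change in only a few directions at each vertex.

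The difficulty is to keep a level from adding $\Omega(K)$ to the VC dimension. We erase positive labels pseudorandomly as they propagate. Once about $K\log K$ sufficiently different points have to stay positive, only polynomially many sequences of directions remain available. Each further level then costs only $O(\log K)$ in VC dimension.

To make the propagation consistent in a finite structure, we use Otto's coset-acyclic groups [18]. Related finite complexes were used for a different separation in learning theory in [2].

## 2. Finite groups whose cosets look like subtrees

Let $G$ be a group generated by a finite set $E$ of distinct elements of order two. For $\alpha\subseteq E$, let $G[\alpha]$ be the subgroup generated by $\alpha$. A *coset* always means a set $gG[\alpha]$.

The next lemma is a form of Otto's theorem [18]. We include a proof, following his method of amalgamation chains.

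**Lemma 4.** Let each element of a finite set $E$ act as an involution on a finite set $Z$, and let $N\ge3$. There is a finite group $G$ as above, acting on $Z$ on the right with the generators acting as prescribed, such that:

- **(a)** $G[\alpha]\cap G[\beta]=G[\alpha\cap\beta]$ for all $\alpha,\beta\subseteq E$.
- **(b)** For every family of at most $N$ cosets, there is a tree with vertex set $G$ in which each of them induces a subtree.

The edges of this tree need not be edges of the Cayley graph.

*Proof.* A *chain* in $G$ consists of cosets $C_i=g_iG[\alpha_i]$ for $1\le i\le n$, where $n\le N$, together with cosets $I_i\subseteq C_i\cap C_{i+1}$ of $G[\alpha_i\cap\alpha_{i+1}]$ for $1\le i<n$. We require $I_{i-1}\cap I_i=\emptyset$ for $1<i<n$. The *rank* of the chain is $\max_i|\alpha_i|$.

Its *unfolding* is the disjoint union of the $C_i$, with the copies of $I_i$ in $C_i$ and $C_{i+1}$ identified. Each point of the unfolding lies in one copy or in two consecutive copies. A letter $e\in E$ acts on the unfolding by right multiplication on every $C_i$ with $e\in\alpha_i$, and fixes all other points. This is a well-defined involution.

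Consider the following property.

> $(P_r)$ Every word over $E$ that is trivial in $G$ acts trivially on the unfolding of every chain of rank at most $r$.

Property $(P_r)$ implies (a) whenever $|\alpha|\le r$. To see this, use the chain consisting of $G[\alpha]$ alone. A word sends its point $1$ to the product of those letters that belong to $\alpha$. If $g$ can be written both over $\alpha$ and over $\beta$, the two words act in the same way, so $g\in G[\alpha\cap\beta]$.

Start with the subgroup of $\mathrm{Sym}(Z)\times(\mathbb Z/2)^E$ in which $e$ is its prescribed involution paired with the $e$-th unit vector. It satisfies $(P_0)$.

Suppose $G$ satisfies $(P_r)$. Let $G'$ be the permutation group generated by $E$ on the disjoint union of $G$, under right multiplication, and all unfoldings of chains of $G$ of rank at most $r+1$. This finite group maps onto $G$. We claim that the map is injective on $G'[\beta]$ whenever $|\beta|\le r+1$.

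Take a word $w$ over $\beta$ that is trivial in $G$, and an orbit of the letters of $\beta$ in one of these unfoldings. The orbit is a union of *pieces*, where a piece is a coset of $G[\beta\cap\alpha_i]$ inside $C_i$.

- If some piece of the orbit has $\beta\subseteq\alpha_i$, it is the whole orbit, and $w$ acts trivially on it.
- Otherwise every piece has $|\beta\cap\alpha_i|\le r$. By the case of (a) just proved, a piece in $C_i$ meets $I_i$ in at most one coset of $G[\beta\cap\alpha_i\cap\alpha_{i+1}]$. It therefore meets at most one piece in $C_{i+1}$, and likewise at most one in $C_{i-1}$. The orbit is thus the unfolding of a chain of rank at most $r$, and $w$ acts trivially by $(P_r)$.

This proves the claim. It follows that every chain of $G'$ of rank at most $r+1$ maps to a chain of $G$ with an isomorphic unfolding. Hence $G'$ satisfies $(P_{r+1})$. After $|E|$ steps we obtain a group, again called $G$, that satisfies $(P_{|E|})$ and therefore (a).

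In this group, every chain with $n\ge3$ has $C_1\cap C_n=\emptyset$. Otherwise, take $g\in C_1\cap C_n$. Walk from $g$ to $I_1$ using letters of $\alpha_1$, then to $I_2$ using letters of $\alpha_2$, and so on, returning to $g$ using letters of $\alpha_n$. The resulting word is trivial in $G$. In the unfolding it sends a point of $C_1$ into the disjoint copy $C_n$, a contradiction.

By (a), we can take $I_i=C_i\cap C_{i+1}$ whenever this intersection is nonempty. The case $n=3$ shows that three pairwise intersecting cosets have a common point. Since nonempty intersections of cosets are cosets, induction gives the same for any number of cosets. The cases $n\ge4$ show that the intersection graph of at most $N$ cosets is chordal.

The maximal cliques of a chordal graph can be arranged in a tree so that those containing any given vertex form a subtree [9]. Represent each maximal clique $M$ of our family by a common point $p_M$. The members of the family containing $p_M$ are exactly those of $M$, so these points are distinct. Attach each remaining $g\in G$ as a leaf to a point $p_M$ such that $M$ includes all members containing $g$. This tree proves (b). ∎

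## 3. States and their evolution

Fix a sufficiently large integer $K$, and put
$$t=K^3,\qquad L=\lceil K\ln K\rceil,\qquad D=20L,\qquad m=\lceil17D\log_2K\rceil .$$
Then $L,D,m\le K^2$. Elements of $[K]=\{1,\dots,K\}$ are called *directions*. A word over $[K]$ is *reduced* if consecutive letters differ.

By the theorem of Erdős and Sachs [7], there is a $K$-regular graph of girth at least $g$ with at most $4\sum_{i=1}^{g-2}(K-1)^i$ vertices. Take $g=2t+1$, pass to the bipartite double cover, and colour its edges properly with $[K]$ using König's theorem. Call its vertex set $Z$, and write $zk$ for the neighbour of $z$ in colour $k$. Then $|Z|\le K^{3t}$, and distinct reduced words of length at most $t$ lead from any given vertex to distinct vertices.

Define sets of *living states* by
$$\Sigma_0=\{*\},\qquad \Sigma_i=\Sigma_{i-1}\times\bigl(\{(0,0)\}\cup([t]\times[K])\bigr).$$
Thus $|\Sigma_i|=(tK+1)^i\le K^{5i}$. A state $(\sigma,a,j)$ has *age* $a$ and *last direction* $j$. It is *young* if $a<t$ and *old* if $a=t$. There is also a *dead* state $\bot$. We interpret $(\bot,0,0)$ as $\bot$.

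At level $i\in[L]$ we use a table $h_i:Z\times\Sigma_{i-1}\times[2t]\to[K]$. Let $z\in Z$ and $A\subseteq\Sigma_{i-1}\times[t]$. A reduced word $k_1\cdots k_n$, with $0\le n\le t$, is *safe for $A$ from $z$* if
$$k_b\ne h_i(zk_1\cdots k_{b-1},\ \sigma,\ a+b-1)\qquad\text{for all }b\in[n]\text{ and }(\sigma,a)\in A .$$

**Lemma 5.** The table $h_i$ can be chosen so that, for every $z$ and every $A$ of size $D$, fewer than $t$ words are safe. In particular, all these safe words have length at most $t-2$.

*Proof.* Choose the entries independently and uniformly. Prefixes of safe words are safe. So if there are at least $t$ safe words, there is a prefix-closed set $R$ of exactly $t$ safe words. There are at most $(tK)^t$ candidates for $R$.

Fix $z,A,R$, and let $n_w$ be the number of one-letter extensions of $w$ in $R$. For each $w\in R$ and $(\sigma,a)\in A$, the entry $h_i(zw,\sigma,a+|w|)$ must avoid $n_w$ values. These entries are distinct, and $\sum_wn_w=t-1$. The probability that all words of $R$ are safe is therefore at most $e^{-D(t-1)/K}$.

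The total failure probability is at most
$$K^{3t}\cdot K^{(5L+3)D}\cdot K^{4t}\cdot e^{-D(t-1)/K}.$$
This is less than one for large $K$, because $D(t-1)/(2K)$ exceeds both $7t\ln K$ and $(5L+3)D\ln K$. The last assertion follows by counting prefixes. ∎

Fix such tables. At level $i$, a *step in direction $k$ from $z$* acts on states by
$$(\sigma,a,j)\longmapsto
\begin{cases}
(\sigma,1,k)&\text{if }a=0,\\
(\sigma,a+1,k)&\text{if }1\le a<t\text{ and }k\notin\{j,\ h_i(z,\sigma,a)\},\\
(\sigma,t,j)&\text{if }a=t\text{ and }k\ne j,\\
\bot&\text{otherwise.}
\end{cases}$$
A *jump* with set $J\subseteq[K]$ kills all young states and all old states whose last direction is in $J$. It leaves the other old states unchanged. Dead states stay dead under both operations.

To *apply the word* $k_1\cdots k_n$ from $z$ is to make step $k_1$ from $z$, then step $k_2$ from $zk_1$, and so on. A *move* applies a word, possibly empty, and then optionally makes one jump.

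Every sequence of steps and jumps has the same effect as a single move. Indeed, after the first jump only old states remain alive, and every further operation merely kills those with certain last directions.

## 4. The construction

For $0\le i\le L$ we construct a set $X_i$ of points, a set $Q_i$ of concept indices, and values
$$c(x)\in\Sigma_i\cup\{\bot\}\qquad(c\in Q_i,\ x\in X_i).$$
The binary concept represented by $c$ is its support $\{x:c(x)\ne\bot\}$. Different indices are allowed to have the same support. The class $\mathcal C$ of Theorem 1 will be the set of supports at level $L$.

At level $0$ there are one point and two indices, and both values are $*$.

Suppose level $i-1$ has been constructed. Let $E=Q_{i-1}\times[K]$, and let $(q,k)$ act on $Z$ by $z\mapsto zk$. Take $G$ from Lemma 4 with
$$N=m(|E|+1)^{2t}(|E|+K).$$
Fix $z_0\in Z$ and put $z(g)=z_0g$. Let $G_k$ be the subgroup generated by all $(q,k')$ with $k'\ne k$. The cosets $gG_k$ are called *walls*. By Lemma 4(a), $(q,k)\notin G_k$.

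Cayley edges $\{g,ge\}$ are also cosets. Hence every $U\subseteq G$ with $|U|\le m$ has an *adapted tree*. This is a tree on $G$ in which every Cayley edge and every wall that contains an element within Cayley distance $2t$ of $U$ induces a subtree. In particular, those Cayley edges are edges of the tree.

A *route* from $o\in G$ is a sequence $e_1,\dots,e_a$ of generators $e_b=(q_b,k_b)$, where $1\le a\le t$ and $k_1\cdots k_a$ is reduced. Its *endpoint* is $g=oe_1\cdots e_a$. Its *cell* is $\{g\}$ if $a<t$, and the wall $gG_{k_t}$ if $a=t$.

Take any tree adapted to a set containing $o$, and root it at $o$. Routes are non-backtracking walks in this tree, so they are descending paths. The cell of a route of length $t$ is a subtree that contains the endpoint but not its parent. Consequently:

> **(C)** Every cell is a subtree whose top vertex is the endpoint of its route. Cells of distinct routes from $o$ are disjoint, and none contains $o$.

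Put
$$X_i=G\times X_{i-1},\qquad Q_i=G\times Q_{i-1}.$$
Call $o$ the *owner* of the point $x=(o,\xi)$. For $v\ne o$, define the *state of $x$ at $v$*, written $s_x(v)$, as follows.

- If $v$ lies in the cell of the route $(q_1,k_1),\dots,(q_a,k_a)$ from $o$, apply the word $k_1\cdots k_a$ from $z(o)$ to the state $(q_1(\xi),0,0)$.
- If $v$ lies in no such cell, put $s_x(v)=\bot$.

This is well defined by (C). Note that the result depends on $q_1$ but not on $q_2,\dots,q_a$. Finally, for $c=(v,q)$ and $x=(o,\xi)$, put
$$c(x)=\begin{cases}(q(\xi),0,0)&\text{if }v=o,\\ s_x(v)&\text{if }v\ne o.\end{cases}$$

Associate an operation with each directed edge $g\to g'$ of an adapted tree. If $g'=g\cdot(q,k)$ for a generator $(q,k)$, it is step $k$ from $z(g)$. Otherwise it is the jump with set $\{k:g'\notin gG_k\}$.

**Lemma 6 (propagation).** Let $x=(o,\xi)$. Take a tree adapted to a set containing $o$, rooted at $o$, and let $g'$ be a child of $g$.

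- If $g\ne o$, then $s_x(g')$ is obtained from $s_x(g)$ by the operation of $g\to g'$.
- If $g=o$, it is obtained by that operation from $(q(\xi),0,0)$. Here $q$ is the first coordinate of the generator when the operation is a step, and is arbitrary when it is a jump.

*Proof.* If $g'$ is the endpoint of a route, this is the definition.

Suppose $g'$ lies in a cell but is not its top vertex. Then $g$ and $g'$ lie in the same cell $gG_j$, and their common state is dead or old with last direction $j$. Since $g'\in gG_j$, the operation is a step in a direction other than $j$, or a jump whose set omits $j$. It preserves the state.

Finally, suppose $g'$ lies in no cell. We must check that the operation kills any living state at $g$. If that state is young, the operation is a jump or a step repeating its last direction, since any other step would make $g'$ the endpoint of a route. If it is old with last direction $j$, then $gG_j$ is a cell, so $g'\notin gG_j$. The operation is then step $j$ or a jump whose set contains $j$. In each case the state dies. ∎

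### The teaching lower bound

We say that a point separates two indices if it separates their supports.

**Lemma 7.** There is a $Ki$-regular graph $H_i$ on $Q_i$ such that adjacent indices have different supports, and each point separates each index from at most three of its neighbours.

*Proof.* Let $H_0$ have no edges. In $H_i$, join $(v,q)$ to

- the *inherited neighbours* $(v,q')$, for the neighbours $q'$ of $q$ in $H_{i-1}$;
- the *new neighbours* $(v\cdot(q,k),\,q)$, for $k\in[K]$.

The generators are distinct involutions, so this is a simple $Ki$-regular graph.

Consider the index $(v,q)$ and a point $x=(o,\xi)$. If $o=v$, then $x$ separates the index from none of its new neighbours, because a step never kills a state of age zero. By induction, it separates the index from at most three inherited neighbours.

If $o\ne v$, then $x$ separates the index from none of its inherited neighbours. Take a tree adapted to $\{o,v\}$, rooted at $o$. At most one of the $K$ elements $v\cdot(q,k)$ is the parent of $v$. The others are children, and their states are obtained from $s_x(v)$ by step $k$. A dead state stays dead, and a living state dies in at most two directions. So $x$ separates the index from at most three new neighbours.

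It remains to show that adjacent supports differ. For inherited neighbours this follows by induction, using points owned by $v$. For a new neighbour in direction $k$, choose $q'\ne q$ in $Q_{i-1}$. All supports are nonempty by induction, so we can choose $\xi$ with $q'(\xi)\ne\bot$. Put $o=v\cdot(q',k)$. The point $(o,\xi)$ has state $(q'(\xi),1,k)$ at $v$. By Lemma 6, it is dead at the child $v\cdot(q,k)$. ∎

We now count edges, as was done for one-inclusion graphs in [15]. Suppose $\mathcal C$ has a non-clashing map of size $r$. Every edge of $H_L$ must be separated by a point assigned to one of its ends. The points assigned to an index separate at most $3r$ of the edges at that index. Thus $3r|Q_L|\ge KL|Q_L|/2$, and
$$\mathrm{NCTD}(\mathcal C)\ge KL/6.\tag{1}$$

## 5. The VC dimension

**Proposition 8.** The class $\mathcal C$ has at most $K^{16D}$ traces on any set of at most $m$ points.

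We first show that every trace arises from a sequence of moves, one per level. We then count the possible results.

### 5.1 From concepts to moves

A *configuration* on a set $Y$ at level $i$ is a pair $(z,s)$ with $z\in Z$ and $s:Y\to\Sigma_i\cup\{\bot\}$. A move from $z$ acts on all the states $s(y)$ simultaneously. The resulting vector of states is its *outcome*.

**Lemma 9.** Let $Y\subseteq X_i$ with $1\le|Y|\le m$, and let $U$ be its set of owners. There is a list of at most $K^8$ configurations on $Y$ such that, for every $c\in Q_i$, the vector $c|_Y$ is the outcome of a move from either

1. a listed configuration, or
2. the configuration $\bigl(z(u),\,(u,q')|_Y\bigr)$, for some $u\in U$ and $q'\in Q_{i-1}$.

For $i=1$, the second alternative can be omitted.

*Proof.* Fix a tree adapted to $U$, and let $S$ be its smallest subtree containing $U$. Given $c=(v,q)$, let $p$ be the vertex of $S$ nearest to $v$. The path from $p$ to $v$ leads away from every owner. By Lemma 6, all states evolve along it by the same sequence of operations, and hence by one move.

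If $p\in U$, this gives the second alternative. We take $q'=q$ if $v=p$, and otherwise take the $q'$ supplied by Lemma 6 for the first edge. It remains to list configurations for the vertices $p\in S\setminus U$.

If some point has a young state at $p$, then $p$ is at tree distance less than $t$ from that point's owner. For each owner, $S$ is the union of at most $m$ paths starting there. So there are at most $m^2t$ such vertices $p$. We list all their configurations.

At the remaining vertices every state is old or dead. The effect of a move is then independent of $z(p)$, so it suffices to list one configuration for each vector of states. For a given point, old states occur only on cells of routes of length $t$, and the state is constant on each cell. By (C), a path meets at most two of these cells, each in a subpath. Thus at most $4m+1$ vectors without young states occur along any path. At most $m(4m+1)$ occur on $S\setminus U$.

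When $i=1$, the configurations in the second alternative do not depend on $q'$, and we add these to the list. Its total size is at most $m^2t+m(4m+1)+m\le K^8$. ∎

A *script* on $Y$ consists of

- a starting level $b\in[L]$;
- a partition $Y=Y_b\sqcup\dots\sqcup Y_L$, with empty parts allowed;
- for each $b\le i\le L$, a level-$i$ configuration $(z_i,s_i)$ on $Y_i$, with no state of age zero if $i>b$.

A *run* of the script proceeds through levels $b,\dots,L$. At the start of level $i$, the points of $Y_i$ are *born* in the states $s_i$. A point born earlier, which ended level $i-1$ in state $\sigma$, starts level $i$ in state $(\sigma,0,0)$. One freely chosen move from $z_i$ is then applied to all points born so far. The *survivors* are the points alive at the end of level $L$.

**Lemma 10.** For every $Y\subseteq X_L$ with $1\le |Y|\le m$, there is a set of at most $K^{12}$ scripts such that every vector $c|_Y$, $c\in Q_L$, is the final outcome of a run of one of them.

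*Proof.* Regard the points of $X_L$ as sequences $(o_L,\dots,o_1)$ of owners. Apply Lemma 9 at level $L$. In the first alternative, take $b=L$ and use the listed configuration.

In the second alternative, put $u_L=u$ and $z_L=z(u)$. Let $Y_L$ consist of the points whose owner is not $u$. Their states at $u$ do not depend on $q'$ and do not have age zero; these states form $s_L$. Each remaining point $(u,\xi)$ starts level $L$ in state $(q'(\xi),0,0)$. Continue at level $L-1$ with $q'$ and the nonempty set $\{\xi:(u,\xi)\in Y\}$.

The process stops at some level $b\ge1$. The script is determined by $b$, the sequence $u_L,\dots,u_{b+1}$, and one listed configuration. This sequence is a prefix of a point of $Y$. There are therefore at most $LmK^8\le K^{12}$ scripts. ∎

### 5.2 The outcomes of one move

**Lemma 11.** A configuration on at most $m$ points has at most $K^{8D}$ outcomes.

*Proof.* Let the configuration be $(z,s)$. Call a nonempty word *crowded* if applying it leaves at least $D$ distinct young states.

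Suppose $k_1\cdots k_n$ is crowded, and choose $D$ points with distinct young states at the end. After the first step, their states were already distinct and had the form $(\sigma,a,k_1)$ with $1\le a<t$. The word $k_2\cdots k_n$ is safe from $zk_1$ for these $D$ pairs $(\sigma,a)$. By Lemma 5, there are at most $Km^Dt$ crowded words.

Given a move, let $w$ be the shortest nonempty prefix of its word that is not crowded. If there is none, let $w$ be the whole word. The number of possibilities for $w$ is at most
$$(K+1)(Km^Dt+1)\le K^{2D+7}.$$

Fix $w$ and consider the states after applying it. The fate of all the old states is described by a subset of $[K]$. If $w$ is empty or crowded, at most a jump remains, so the young states either all stay unchanged or all die. Otherwise there are fewer than $D$ distinct young states. Each has at most $tK+1$ possible final values, since its first coordinate cannot change.

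The number of outcomes is thus at most $K^{2D+7}\,2^K\,K^{5D}\le K^{8D}$. ∎

### 5.3 Proof of Proposition 8

Fix a script. For each level, also fix its *opening*: the first letter of the word of its move, or the fact that the word is empty. There are at most $(K+1)^L$ choices. We consider only runs with these openings.

Call two points *twins* if they are born at the same level and have equal states just after its opening step. If that level has an empty word, compare their states at birth. This equivalence relation does not depend on the run. Twins have equal states from then on, so every survivor set is a union of twin classes.

**Claim.** At the end of every level, two living points that are not twins have different states.

*Proof.* We use induction on the level. If both points were born earlier, they start the level with different first coordinates, and these do not change.

Suppose they start the level with different ages. If the younger point is still young at the end, their ages still differ. Otherwise it became old at some step $k$ and acquired last direction $k$. The other point was already old and survived that step, so its last direction is not $k$. Neither state changes afterwards.

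In the remaining case, both points are born at this level with the same age $a$. Suppose their final states are equal, with first coordinate $\sigma$. If $a=t$ or the word is empty, their states did not change during the level. Otherwise both were in state $(\sigma,a+1,k)$ after the opening $k$. Either way they are twins. ∎

At most $(m+1)^D$ survivor sets consist of fewer than $D$ twin classes.

Consider a run whose survivor set $W$ has at least $D$ classes. Order these classes by birth level, and choose one point from each of the first $D$. Call the chosen points *anchors*, and let $\ell$ be the birth level of the last anchor. Record the following data.

1. **The anchors.** There are at most $m^D\le K^{2D}$ choices. They determine $\ell$. They also determine the survivors born before level $\ell$, because these are exactly the anchors born before level $\ell$ and their twins.

2. **The states of $Y_\ell$ at the end of level $\ell$.** By Lemma 11, there are at most $K^{8D}$ choices.

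3. **The states of the anchors at the end of level $\ell$.** For each anchor, record its age and last direction at the end of its birth level. At each level, all anchors born earlier start with the pair $(0,0)$ and survive, so they end with a common age and last direction. Record this pair once per level. Together with the script, these records determine the states. There are at most $(tK+1)^{D+L}\le K^{5D+5L}$ choices.

4. **The moves at the levels $i>\ell$.** We show that each has at most $t$ possibilities, given the preceding records.

   The anchors' states at the end of level $i-1$ are known. By the claim, they are $D$ distinct elements $\sigma\in\Sigma_{i-1}$. If the word at level $i$ is empty, there is no jump, since a jump would kill the anchors.

   Otherwise write the word as $kw$, where $k$ is the fixed opening. The anchors survive, so the first $\min(|w|,t-1)$ letters of $w$ form a safe word for the $D$ pairs $(\sigma,1)$ from $z_ik$. By Lemma 5, $|w|\le t-2$, and there are fewer than $t$ possibilities for $w$. The anchors are still young after $kw$, so again there is no jump.

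   All these moves together have at most $t^L=K^{3L}$ possibilities.

The records determine $W$. Item 1 gives the survivors born before level $\ell$, and items 2 and 4 give the final states of all other points.

Summing over scripts and openings, the number of traces is at most
$$K^{12}(K+1)^L\Bigl((m+1)^D+K^{15D+8L}\Bigr)\ \le\ 2K^{15D+10L+12}\ \le\ K^{16D},$$
because $D=20L$. This proves Proposition 8. ∎

## 6. The dual class and the main theorems

**Proposition 12.** For any $n\le m$ indices $c_1,\dots,c_n\in Q_i$, there are at most $K^{17i}$ distinct vectors $(c_1(x),\dots,c_n(x))$ with $x\in X_i$.

*Proof.* The case $i=0$ is clear. Let $i\ge1$, write $c_r=(v_r,q_r)$, and put $U=\{v_1,\dots,v_n\}$. A *face* is a singleton or a wall that contains an element of $U$. There are at most $m(K+1)$ faces.

A *bridge* between disjoint faces $F,F'$ is a Cayley path of length at most $2t$ that meets $F$ exactly in its first vertex and $F'$ exactly in its last. Two faces have at most one bridge. Indeed, given two bridges, take a tree adapted to their first vertices. Both are then the unique path joining the disjoint subtrees $F$ and $F'$.

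Let $P$ consist of $U$ and all vertices of bridges. Then
$$|P|\le m+m^2(K+1)^2(2t+1)\le K^{10}.$$

Consider $x=(o,\xi)$. Take all routes from $o$ whose cells meet $U$, and include the empty route if $o\in U$. If there are none, the vector consists entirely of $\bot$. Otherwise let $\rho$ be their longest common prefix, and let $g$ be its endpoint.

If $\rho$ has length $t$, the vector is determined by one face and one state. There are at most $m(K+1)(|\Sigma_i|+1)$ such vectors.

If $\rho$ is shorter, then either $g\in U$, or two of the routes diverge at $g$. In the latter case their remaining portions form a bridge, by (C). Hence $g\in P$. There are two cases.

- **$\rho$ is nonempty.** The vector is determined by $g$ and $s_x(g)$. If this state is dead, so is every coordinate. Otherwise it records the length and last direction of $\rho$. Together with $g$, it therefore determines the cells and states of all extensions of $\rho$. This gives at most $K^{10}(|\Sigma_i|+1)$ vectors.
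- **$\rho$ is empty.** Then $o\in P$. For fixed $o$, each value $c_r(o,\xi)$ is a function of $q'_r(\xi)$ for some $q'_r\in Q_{i-1}$ independent of $\xi$. By induction, this gives at most $K^{10}K^{17(i-1)}$ vectors.

The total is at most $K^{11+5i}+K^{17i-7}\le K^{17i}$. ∎

**Proof of Theorem 1.** We have $2^m\ge K^{17D}$. Propositions 8 and 12 show that the VC dimension and dual VC dimension of $\mathcal C$ are less than $m=\Theta(K\log^2K)$. By (1),
$$\mathrm{NCTD}(\mathcal C)\ge KL/6=\Omega(K^2\log K).$$
Given a sufficiently large $d$, choose the largest $K$ for which $m\le d$. Then $K=\Theta(d/\log^2d)$, and $KL/6=\Omega(d^2/\log^3d)$. ∎

**Proof of Theorem 2.** We use the split-graph representation from [4], with an added universal vertex. The vertex set is $X_L\sqcup Q_L\sqcup\{\infty\}$. The set $Q_L$ is a clique, the set $X_L$ is independent, and $\infty$ is adjacent to every other vertex. Join $x\in X_L$ to $c\in Q_L$ when $c(x)\ne\bot$.

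Every ball is a singleton, the whole vertex set, or a closed neighbourhood $N[c]$ or $N[x]$. On any set of $m$ vertices:

- the singletons and the whole set have at most $m+2$ traces;
- the balls $N[c]$ have at most $K^{16D}$ traces, by Proposition 8;
- the balls $N[x]$ have at most $(m+1)K^{17L}$ traces, by Proposition 12.

The sum is less than $K^{17D}\le2^m$. Hence $\mathrm{VCD}(\mathcal B)<m$.

All balls $N[c]$ contain $Q_L\cup\{\infty\}$, and their traces on $X_L$ form $\mathcal C$. A non-clashing map for $\mathcal B$ therefore restricts to one for $\mathcal C$, so $\mathrm{NCTD}(\mathcal B)\ge KL/6$. Choose $K$ as before. ∎

A factor of $\log^3d$ remains between these lower bounds and the upper bound of [13]. We do not know whether either teaching dimension can reach $\Omega(d^2)$.
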